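\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\bl}{\bar\ell}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{A Wong--Zakai theorem on the whole space in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized spacetime regularizations of a nonlinear stochastic heat equation on $\R^d$ converge to its It\^o solution. The dimension is arbitrary, and the noise is white in time with any subcritical regularity in space. The counterterm is produced by a preparation map. The result extends to a class of non-Gaussian noises with long range correlations.
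\end{abstract}

\maketitle

\section{Introduction}

Let $\dot W_1,\dots,\dot W_{l_0}$ be independent centred Gaussian noises on $\R\times\R^d$ with covariance $\delta(t-s)Q(x-y)$. Here $Q$ is a non-negative, symmetric, positive definite measure such that
\begin{equation}\label{Q}
\sup_x Q\big(B(x,r)\big)\lesssim r^{d-\alpha}\qquad(0<r\le1)
\end{equation}
for some $0<\alpha<2$. Set $\eta:=1-\alpha/2$. We study the It\^o system
\begin{equation}\label{Ito}
du=\big(\Delta u+f(u)\big)dt+\sigma(u)\,dW,\qquad u(0)=u_0,
\end{equation}
where $u$ takes values in $\R^{d_0}$ and $\sigma(u)dW=\sum_l\sigma_l(u)dW_l$. The main examples are spacetime white noise, with $d=\alpha=1$, and the Riesz kernels $Q=|x|^{-\alpha}$. Periodic $Q$ are allowed, so tori are included. Condition \eqref{Q} holds for some $\alpha<2$ exactly when the reinforced Dalang condition $\int(1+|k|^2)^{\kappa-1}\widehat Q(dk)<\infty$ holds for some $\kappa>0$. The noise has parabolic regularity just below $\eta-2$, so $\eta>0$ is the subcriticality condition.

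Fix a smooth function $\rho$ of integral $1$, supported in $[-\frac12,\frac12]\times B(0,1)$, with $\rho(t,-x)=\rho(t,x)$. Put $\rho_\eps(t,x):=\eps^{-d-2}\rho(t/\eps^2,x/\eps)$ and $\xi^\eps:=\rho_\eps*\dot W$. The Wong--Zakai problem \cite{WZ} is to recover $u$ from classical equations driven by $\xi^\eps$, corrected by a function of the solution.

Let us see where the difficulty lies. The $n$-th Picard iteration produces in $\sigma(u)\xi^\eps$ a drift of size $\eps^{n\eta-2}$, so the number of divergences is unbounded as $\eta$ goes to $0$. These drifts are not functions of $u(t,x)$, since they involve averages of $u$ at scale $\eps$. Replacing the averages by point values leaves terms like $\eps^{2\eta}|\nabla u|^2$, which can diverge in turn and which feel every scale between $\eps$ and $1$. One function of $u$ has to cancel all of this and leave no finite drift behind.

Hairer \& Pardoux \cite{HP} solved the problem for spacetime white noise on the circle, where three counterterms are needed. Chandra \& Shen \cite{CS} treated non-Gaussian approximations in the same setting, and the identification argument of \cite{HP} is adapted to a spatially correlated noise in Appendix F of \cite{RA}. On the whole line the result is known for linear $\sigma$, from the works of Hairer \& Labb\'e \cite{HL} and Gu \& Tsai \cite{GT}. If time is regularized much more finely than space, only the It\^o--Stratonovich correction survives \cite{BMS,Ger}. The general theory of regularity structures \cite{Hai,BHZ,BCCH,CH,HS,BSS} covers full subcritical regimes, but it gives a local in time limit on a torus and does not compare this limit with $u$. Moreover its probabilistic hypotheses are not designed for a covariance like $\delta(t)|x|^{-\alpha}$, which is singular on a whole hyperplane. To our knowledge the problem was open for arbitrarily small $\eta$. It was also open for nonlinear $\sigma$ on the whole space, even when $d=1$.

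We solve it with the counterterm of Bailleul \& Bruned \cite{BB}. The trees $\tau$, their number of nodes $|\tau|$, the functions $\Upsilon(\tau)$, the factors $S(\tau)$ and the explicit constants $c_\eps(\tau)$ are defined in Section \ref{Trees}. The constants do not depend on $f,\sigma,u_0$. With $N:=\lceil2/\eta\rceil$, consider
\begin{equation}\label{WZ}
(\partial_t-\Delta)u^\eps=f(u^\eps)+\sigma(u^\eps)\xi^\eps-\sum_{|\tau|\le N}c_\eps(\tau)\frac{\Upsilon(\tau)(u^\eps)}{S(\tau)},\qquad u^\eps(0)=u_0.
\end{equation}
We assume throughout that $u_0$ is bounded and $\eta$-H\"older, that $f$ is Lipschitz, that $\sigma$ is smooth with derivatives of polynomial growth, and that $\Upsilon(\tau)$ is Lipschitz for $|\tau|\le N$. This covers $\sigma\in C_b^\infty$, affine $\sigma$, and all $\sigma$ with $|D^j\sigma(a)|\lesssim(1+|a|)^{1-j}$ for every $j$. Then \eqref{WZ} has a unique solution with at most exponential growth in space.

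\begin{theorem}\label{Main}
Let $u$ be the solution of \eqref{Ito}. For all $T,n>0$ and $\gamma'<\eta$ one has
\begin{equation}\label{Conv}
\mathbb P\Big(\sup_{t\le T,\ |x|\le1/\eps}\big|u^\eps(t,x)-u(t,x)\big|>\eps^{\gamma'}\Big)\lesssim\eps^n .
\end{equation}
\end{theorem}

The exponent $\eta$ cannot be improved; see the remarks at the end. It agrees with the rate $1/2$ found by Gerencs\'er, Hsu \& Steele \cite{GHS} for the KPZ equation on the circle, where they also reach the endpoint.

The same proof deals with non-Gaussian noises. Let $\Psi\in C^2(\R)$ have bounded first and second derivatives, and put
\begin{equation}\label{Noise}
V_l:=\eps^{2-\eta}\rho_\eps*\dot W_l,\qquad\xi_l^\eps:=\eps^{\eta-2}\Psi(V_l),\qquad\beta:=\E\,\Psi'(V_1(0,0)).
\end{equation}
The field $V$ has bounded variance. Theorem \ref{Main} is the case $\Psi=\mathrm{Id}$, $\beta=1$.

\begin{theorem}\label{Univ}
Let $Q=|x|^{-\alpha}$ with $\alpha<\min(2,d)$, so that $\beta$ does not depend on $\eps$. Let $u^\eps$ solve \eqref{WZ} with the noise \eqref{Noise}, and let $u$ solve \eqref{Ito} with $\beta\sigma$ in place of $\sigma$. Then \eqref{Conv} holds for every $\gamma'<\min\big(\eta,\frac\alpha2,\frac{d-\alpha}2\big)$.
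\end{theorem}

For a weak universality result with long range additive noise, at the level of models, see Gabriel \& Tempelmayr \cite{GaT}.

A word on the method. The preparation maps of \cite{Bru,BB} renormalize at the root only, and each counterterm is chosen to cancel the mean of an object that is already renormalized. In \cite{BB} these counterterms may depend on the spacetime point. The counterterms of Section \ref{Scales} also cancel such means; they depend on the value of the solution and are built by induction on scales. Consecutive scales differ by a small power of $\eps$, so there are finitely many steps and most bounds can be crude. In Section \ref{Ident} the morphism property of \cite{BB} shows that the resulting counterterm is the one in \eqref{WZ}, up to a small error. Section \ref{Limit} identifies the limit. Renormalizing an SPDE scale by scale is an idea of Kupiainen \cite{Kup}, developed by Duch \cite{Duch}. Estimating means and Malliavin derivatives separately comes from \cite{LOTT}, and we use conditional moments as in stochastic sewing \cite{Le}.

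\medskip

\noindent\textbf{Notations --} {\it Put $\Lambda:=\log(1/\eps)$. In the spirit of \cite{EKY} we write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\kappa>0$ one has $|X|\lesssim\eps^{-\kappa}Y$ for small $\eps$, uniformly in the spacetime arguments. A quantity is $O(\eps^\infty)$ if it is $O(\eps^n)$ for all $n$. The heat semigroup is $P_t$, with kernel $p_t$. The norm of $L^q(\Omega)$, $q\ge2$, is $\|\cdot\|_q$. We set $\|g\|_H^2:=\iint g(x)\cdot g(x-y)\,Q(dy)dx$. For a random field $g$ we write $\cN_q(g)$ for the $H$-norm of $z\mapsto\|g(z)\|_q$.}

\section{Decorated trees and preparation maps}\label{Trees}

We need the setting of \cite{BB} with no polynomial decorations. Our trees are rooted and non-planar, and each node carries a label in $\{1,\dots,l_0\}$. We write $\tau=\zeta_l\prod_{i=1}^n\cI(\tau_i)$ if the root has label $l$ and bears the subtrees $\tau_1,\dots,\tau_n$. Let $S(\tau)$ be the number of automorphisms of $\tau$, and set
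\[
\Upsilon(\tau):=D^n\sigma_l\big[\Upsilon(\tau_1),\dots,\Upsilon(\tau_n)\big].
\]
Denote by $\prod_i\cI(\tau_i)\star\nu$ the sum of all the ways of grafting each $\tau_i$ on a node of the tree $\nu$. The Leibniz rule gives the morphism property of \cite[Section 2]{BB},
\begin{equation}\label{Morph}
\Upsilon\Big(\prod_{i=1}^n\cI(\tau_i)\star\nu\Big)=D^n\Upsilon(\nu)\big[\Upsilon(\tau_1),\dots,\Upsilon(\tau_n)\big].
\end{equation}

A \emph{trunk} of $\tau$ is a connected set $\nu$ of nodes containing the root. Removing it leaves a forest $\tau\setminus\nu$, possibly empty. To a real function $c$ on trees we associate the preparation map
\[
R\tau:=\tau-\sum_{\nu\text{ trunk of }\tau}c(\nu)\prod_{\tau'\in\tau\setminus\nu}\cI(\tau').
\]
Given a noise $\xi$, define inductively a linear and multiplicative map $\Pi^\times$ by
\[
\Pi^\times\zeta_l=\xi_l,\qquad\Pi^\times\cI(\tau)=X_\tau,\qquad X_\tau(t):=\int_0^tP_{t-s}\,\Pi^\times(R\tau)(s)\,ds.
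\]
The field $X_\tau$ depends on $c(\tau)$ only through the additive term $-c(\tau)t$. So the following definition makes sense, by induction on $|\tau|$.

\begin{definition}
The constants $c(\tau)$ of the noise $\xi$ are fixed by the conditions $\E X_\tau(1,0)=0$. Those of $\xi^\eps$ are denoted by $c_\eps(\tau)$. We set $C_n:=\sum_{|\tau|=n}c(\tau)\Upsilon(\tau)/S(\tau)$.
\end{definition}

For $a\in\R^{d_0}$ and smooth functions $G=(G_n)_{n\ge1}$, let ${\sf U}[G]=a+\sum_{n\ge1}\theta^n{\sf U}_n[G]$ be the formal power series that solves
\begin{equation}\label{Formal}
(\partial_t-\Delta){\sf U}=\theta\sigma({\sf U})\xi-\sum_{n\ge1}\theta^nG_n({\sf U}),\qquad{\sf U}(0)=a.
\end{equation}

\begin{lemma}\label{Alg}
If $G_{n'}=C_{n'}$ for all $n'<n$, then $\E\,{\sf U}_n[G](1,0)=(C_n-G_n)(a)$.
\end{lemma}

\begin{proof}
Put ${\sf U}:=a+\sum_\tau\theta^{|\tau|}\Upsilon(\tau)(a)X_\tau/S(\tau)$. Taylor's formula and \eqref{Morph} give, for every tree $\nu$,
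\begin{align*}
\theta^{|\nu|}\frac{\Upsilon(\nu)({\sf U})}{S(\nu)}
&=\sum_{m\ge0}\sum_{\tau_1,\dots,\tau_m}\theta^{|\nu|+\sum_i|\tau_i|}\,\frac{\Upsilon\big(\prod_i\cI(\tau_i)\star\nu\big)(a)}{m!\,S(\nu)\prod_iS(\tau_i)}\prod_iX_{\tau_i}\\
&=\sum_\tau\theta^{|\tau|}\frac{\Upsilon(\tau)(a)}{S(\tau)}\sum_{\substack{\nu'\text{ trunk of }\tau\\ \nu'\simeq\nu}}\ \prod_{\tau'\in\tau\setminus\nu'}X_{\tau'}.
\end{align*}
The second equality is the duality between $\star$ and root extraction, which is also the composition rule of B-series \cite[Section III.1]{HLW}. Indeed, if a pair $(\tau,\nu')$ has $s$ automorphisms, the graftings that produce its isomorphism class have total weight $1/s$, and $S(\tau)/s$ trunks of $\tau$ lie in this class.

Apply the identity with $\nu=\zeta_l$ and multiply by $\xi_l$. Apply it again with a general $\nu$ and multiply by $-c(\nu)$. After summation, the right hand side of \eqref{Formal} with $G=C$ equals $\sum_\tau\theta^{|\tau|}\Upsilon(\tau)(a)\Pi^\times(R\tau)/S(\tau)$. Hence ${\sf U}={\sf U}[C]$ and $\E\,{\sf U}_n[C](1,0)=0$. Finally ${\sf U}_n[G]$ depends only on $G_1,\dots,G_n$, and it depends on $G_n$ only through the additive term $-tG_n(a)$.
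\end{proof}

\section{Renormalization one scale at a time}\label{Scales}

\subsection{The truncated flow}
In this section and the next, $\rho$ is supported in $[0,1]\times B(0,1)$, and both the noise and the coefficients are truncated. Section \ref{Limit} reduces the theorems to this situation.

Fix a smooth $\chi$ supported in $[-2,2]$ with $\chi(y)=y$ on $[-1,1]$. Put
\[
\widetilde\Psi(y):=\Psi\big(\Lambda\chi(y/\Lambda)\big),\qquad\xi_l:=\eps^{\eta-2}\widetilde\Psi(V_l).
\]
One has surely $|\xi|\prec\eps^{\eta-2}$. The law of $\xi$ is invariant under spacetime translations and under $x\mapsto-x$. The field $\xi(t,\cdot)$ depends only on the increments of $W$ in $[t-\eps^2,t]$. Omitting the index $l$, its Malliavin derivative is
\[
\cD_{r,z}\xi(t,y)=\widetilde\Psi'(V(t,y))\,\rho_\eps(t-r,y-z),
\]
and $\widetilde\Psi'$ is bounded uniformly in $\eps$.

We denote by $\E_s$ the integration over the increments of $W$ after time $s$, the past being frozen, and we set $\|X\|_{q,s}:=(\E_s|X|^q)^{1/q}$. All our bounds on such quantities hold uniformly in the past. So we may substitute in them any argument that is measurable at time $s$. We use the Clark--Ocone formula \cite{Nua} and the Burkholder inequality in the form
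\begin{equation}\label{CO}
X-\E_sX=\int_s^\infty\langle\E_r\cD_rX,dW_r\rangle,\qquad\Big\|\int\langle g_r,dW_r\rangle\Big\|_q^2\lesssim\int\cN_q(g_r)^2\,dr.
\end{equation}
The inequality uses $Q\ge0$, and it also holds with $\|\cdot\|_{q,s}$ for integrals over times after $s$.

Let $B=B_\eps$ satisfy $1\le B\prec1$. For a function $G$ on $\R^{d_0}$, write $\br G\prec A$ if $G$ is smooth, vanishes outside the ball of radius $B$, and $\|G\|_{C^j}\prec A$ for all $j$. Here $\sigma$ may depend on $\eps$, and we assume $\br\sigma\prec1$. Given a coupling $\Theta$ and a smooth $F$ supported in the same ball, let $\Phi_{s,t}$ be the flow on $C_b(\R^d)$ of
\begin{equation}\label{Flow}
(\partial_t-\Delta)w=\Theta\sigma(w)\xi-F(w).
\end{equation}
For fixed $\eps$ the reaction term has bounded derivatives in $w$. So $\Phi_{s,t}$ is smooth and Malliavin differentiable, and its derivatives solve the linearized equations.

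A \emph{datum} is a continuous $\varphi$ with $\|\varphi\|_\infty\le AB$, where $A\ge1$ is any fixed number. Implicit constants may depend on $A$. The reaction vanishes outside the ball of radius $B$, so the flow preserves this bound by the maximum principle. Set
\[
Z_{s,t}(\varphi):=\Phi_{s,t}(\varphi)-P_{t-s}\varphi,\qquad M_{s,t}(\varphi):=\E_sZ_{s,t}(\varphi).
\]
We measure locality with
\[
\|\psi\|_{x,\ell}:=\sup_ye^{-|x-y|/\ell}|\psi(y)|,\qquad\psi^*(x):=\sup_{|y-x|\le\eps}|\psi(y)|.
\]
Note that $(P_t\psi)^*\le P_t\psi^*$. Since $|\psi(y')|\le\psi^*(y)$ whenever $|y-y'|\le\eps$, one has for $\ell\ge\eps$
\begin{equation}\label{Max}
\|\psi\|_{x,\ell}^q\lesssim\eps^{-d}\int e^{-q|x-y|/\ell}\,\psi^*(y)^q\,dy.
\end{equation}

Fix a small $\delta>0$ with $1/\delta\in\mathbb N$. For $0\le k\le1/\delta$ set
\begin{gather*}
L:=\eps^{-\delta},\qquad\ell_k:=L^k\eps,\qquad h_k:=\ell_k^2,\qquad\bl_k:=\Lambda^2\ell_k,\\
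e_k(y):=\bl_k^{\,-d}e^{-|y|/\bl_k},\qquad\mu:=\Theta\eps^\eta,\qquad\lambda_k:=\Theta L^d\ell_k^\eta.
\end{gather*}
A covering argument and \eqref{Q} give $p_t*Q\lesssim t^{-\alpha/2}$ for bounded $t$, and $e_k*Q\lesssim\ell_k^{-\alpha}$. For $g\ge0$ one has $\|g\|_H^2\le\|g\|_{L^1}\|g*Q\|_\infty$. Hence, for bounded $t$,
\begin{equation}\label{Hn}
\|p_t\|_H^2\lesssim t^{-\alpha/2},\qquad\|P_te_k\|_H^2\lesssim(t+h_k)^{-\alpha/2}.
\end{equation}

\subsection{State dependent counterterms}
For $a\in\R^{d_0}$, seen as a constant initial condition, put $m_k[F](a):=\E Z_{0,h_k}(a)(0)$. This function vanishes for $|a|\ge B$, since the solution then stays constant.

\begin{definition}
Set $F_{<0}:=0$ and, inductively,
\[
F_k:=\frac{m_k[F_{<k}]}{h_k},\qquad F_{<k+1}:=F_{<k}+F_k.
\]
A function $F$ is \textbf{$k$-admissible} if $\br{F-F_{<k}}\prec\mu/h_k$.
\end{definition}

So $F_k$ is the mean drift that remains at scale $\ell_k$ once the smaller scales have been renormalized.

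\begin{proposition}\label{RG}
Assume $\Theta\ge L^{-2d-4}$, $K\le1/\delta$ and $\lambda_K\le L^{-d-4}$. Let $k\le K$ and let $F$ be $k$-admissible. For all $j\ge0$ and $q\ge2$, uniformly over $0\le t-s\le h_k$, the datum $\varphi$ and $\psi_1,\dots,\psi_j\in C_b$, one has
\begin{align}
\big\|\big(D^jZ_{s,t}(\varphi)[\psi_1,\dots,\psi_j]\big)^*(x)\big\|_{q,s}&\prec\lambda_k\prod_i\|\psi_i\|_{x,\bl_k},\label{Zb}\\
\big|D^jM_{s,t}(\varphi)[\psi_1,\dots,\psi_j](x)\big|&\prec\mu\prod_i\|\psi_i\|_{x,\bl_k}.\label{Mb}
\end{align}
The implicit constants depend on $F$ only through those in the definition of admissibility. In particular $\br{m_k[F]}\prec\mu$ and $\br{F_k}\prec\mu/h_k$.
\end{proposition}

The last claim follows from \eqref{Mb} with constant directions. It shows that a $(k+1)$-admissible function is $k$-admissible. We prove the proposition by induction on $k$, with three lemmas, and we write $w_t:=\Phi_{s,t}(\varphi)$. By polarization we may take all the $\psi_i$ equal when convenient.

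For $k=0$ the reaction term and its derivatives in $w$ are $O_\prec(\mu/\eps^2)$, with $\mu\le L^{-d-4}$. Since $t-s\le\eps^2$, Duhamel's formula and Gronwall's lemma give surely
\[
|D^jZ_{s,t}(\varphi)[\psi,\dots,\psi](x)|\prec\mu\,\|\psi\|_{x,\eps}^j .
\]
This implies \eqref{Zb} and \eqref{Mb}. The first lemma moves to the next scale without using any cancellation.

\begin{lemma}\label{Rough}
If $F$ satisfies \eqref{Zb} at a level $k<K$, then for $t-s\le h_{k+1}$
\[
\big\|\big(D^jZ_{s,t}(\varphi)[\psi_1,\dots,\psi_j]\big)^*(x)\big\|_{q,s}\prec L^2\lambda_k\prod_i\|\psi_i\|_{x,\ell_{k+1}}.
\]
\end{lemma}

\begin{proof}
Cut $[s,t]$ into at most $L^2+1$ intervals at the times $s_i:=(s+ih_k)\wedge t$. Then
\begin{equation}\label{Blocks}
Z_{s,t}(\varphi)=\sum_iP_{t-s_{i+1}}Z_{s_i,s_{i+1}}(w_{s_i}),
\end{equation}
which gives the case $j=0$.

For $j\ge1$ fix $\psi\ne0$ and put $\omega(x):=\|\psi\|_{x,\ell_{k+1}}$. One has $\omega(y)\le e^{|x-y|/\ell_{k+1}}\omega(x)$, so $P_r\omega^j\lesssim\omega^j$ for $r\le h_{k+1}$. Set $w_t^{(j)}:=D^j\Phi_{s,t}(\varphi)[\psi,\dots,\psi]$ and
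\[
N_{j,q}:=\sup_{t\le s+h_{k+1}}\sup_x\ \omega(x)^{-j}\big\|(w_t^{(j)})^*(x)\big\|_{q,s}.
\]
For fixed $\eps$ this is finite, by Gronwall's lemma. For small $\eps$ one has $j\bl_k\le\ell_{k+1}/2$, so \eqref{Max} gives
\[
\big\|\,\|w_t^{(j)}\|_{x,\bl_k}\big\|_{q,s}\lesssim\eps^{-2d/q}N_{j,q}\,\omega(x)^j.
\]
Differentiate \eqref{Blocks} $j$ times, apply \eqref{Zb} at each time $s_i$, and use H\"older's inequality. This yields
\[
\omega(x)^{-j}\big\|\big(D^jZ_{s,t}(\varphi)[\psi,\dots,\psi]\big)^*(x)\big\|_{q,s}\prec L^2\lambda_k\,\eps^{-2d/q}\Big(N_{j,q}+\sum_\pi\prod_{b\in\pi}N_{|b|,jq}\Big),
\]
where $\pi$ runs over the partitions of $\{1,\dots,j\}$ with at least two blocks. The same right hand side, increased by a constant, bounds $N_{j,q}$. Since $L^2\lambda_k\le\eps^{2\delta}$, the term $N_{j,q}$ on the right can be absorbed when $q$ is large. By induction on $j$ we get $N_{j,q}\prec1$ for large $q$, hence for all $q$. Inserting this in the last display, with $q$ arbitrarily large, proves the lemma.
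\end{proof}

The second lemma follows a perturbation of the noise through the scales. In its statement $\cN_q$ is built from $\|\cdot\|_{q,s}$ and acts on the variable $z$ of $\cD_{r,z}$.

\begin{lemma}\label{Mall}
Let $k\le K$, and let $F$ be $0$-admissible and satisfy \eqref{Zb} at all levels below $k$. For $s\le r\le t\le s+h_k$ and $t'\ge t$, with $t'-s$ bounded,
\begin{equation}\label{Ma}
\cN_q\big(P_{t'-t}\cD_rw_t(x)\big)\prec\Theta L^d(t'-r)^{-\alpha/4}.
\end{equation}
If moreover \eqref{Mb} holds at all levels up to $k$, and $t\ge r+\eps^2$, then
\begin{equation}\label{Ma2}
\cN_q\Big(\E_r\big[P_{t'-t}\cD_rw_t-P_{t'-r-\eps^2}\cD_rw_{r+\eps^2}\big](x)\Big)\prec\mu\,\Theta L^d(t'-r)^{-\alpha/4}.
\end{equation}
\end{lemma}

\begin{proof}
The field $\psi_t:=\cD_{r,z}w_t$ solves the linearized equation, with zero value at time $r$ and with source $\Theta\sigma(w)\widetilde\Psi'(V)\rho_\eps(\cdot-r,\cdot-z)$. This source vanishes after $t_0:=r+\eps^2$. As in the case $k=0$, one has surely
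\begin{equation}\label{Bump}
|\psi_t(y)|\prec\Theta e_0(y-z)\qquad(r\le t\le t_0).
\end{equation}
Put $t_i:=t_{i-1}+h_i$ for $1\le i\le k$, so that $t_i-r\le2h_i$ and $t\le t_k$. For $t_{i-1}\le t\le t_i$,
\begin{equation}\label{Chain}
\psi_t=P_{t-t_{i-1}}\psi_{t_{i-1}}+DZ_{t_{i-1},t}(w_{t_{i-1}})[\psi_{t_{i-1}}].
\end{equation}
Assume inductively that $\|\psi^*_{t_{i-1}}(y)\|_{q,s}\prec\Theta e_{i-1}(y-z)$ for all $q$. Then \eqref{Max} gives
\begin{equation}\label{Wt}
\big\|\,\|\psi_{t_{i-1}}\|_{y,\bl_i}\big\|_{q,s}\prec\Theta L^de_i(y-z).
\end{equation}
Since $L^2\lambda_{i-1}\le L^{-d}$, Lemma \ref{Rough} bounds the contribution of the last term of \eqref{Chain} by $\Theta e_i(y-z)$. For the first term, use that $P_{h}e_{i-1}\lesssim L^de_i$ for $h\le h_i$, and that $P_{h_i}e_{i-1}\prec e_i$. We obtain
\[
\|\psi_t^*(y)\|_{q,s}\prec\Theta L^de_i(y-z)\quad(t_{i-1}\le t\le t_i),\qquad\|\psi^*_{t_i}(y)\|_{q,s}\prec\Theta e_i(y-z).
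\]
The second bound closes the induction. The first bound, \eqref{Bump} and \eqref{Hn} give \eqref{Ma}, because $t'-t+h_i\gtrsim t'-r$.

By \eqref{Chain}, the bracket in \eqref{Ma2} is the sum, over the $i$ with $t_{i-1}<t$, of
\[
P_{t'-t_i\wedge t}\,DZ_{t_{i-1},t_i\wedge t}(w_{t_{i-1}})[\psi_{t_{i-1}}].
\]
Applying $\E_{t_{i-1}}$ turns $DZ$ into $DM$. By \eqref{Mb} and \eqref{Wt} the moments of the result are $\prec\mu\Theta L^d(P_{t'-t_i\wedge t}\,e_i)(x-z)$. We conclude with \eqref{Hn}.
\end{proof}

The third lemma is where the choice of $F_k$ is used.

\begin{lemma}\label{Mean}
Assume that Proposition \ref{RG} holds up to a level $k<K$, and let $F$ be $(k+1)$-admissible. Then $|M_{s,t}(\varphi)(x)|\prec\mu$ for $t-s\le h_{k+1}$.
\end{lemma}

\begin{proof}
Write $h=h_k$.

{\bf 1.} We first show that
\begin{equation}\label{Tune}
\|m_k[F]\|_\infty\prec\mu L^{-2}.
\end{equation}
Put $G:=F-F_{<k}$, so $\br G\prec\mu/h$. The functions $F_{<k}+\theta G$ are $k$-admissible uniformly in $\theta\in[0,1]$. For the corresponding solution started from a constant $a$ with $|a|\le B$, variation of constants gives $\partial_\theta w_h=-\int_0^hD\Phi_{r,h}(w_r)[G(w_r)]\,dr$. Therefore
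\[
\partial_\theta\E w_h=-\int_0^h\E\Big[P_{h-r}G(w_r)+DM_{r,h}(w_r)[G(w_r)]\Big]dr=-hG(a)+O_\prec(\mu\lambda_k).
\]
Here we used \eqref{Zb} to bound $w_r-a$, then \eqref{Mb} and $\mu\le\lambda_k$. Integrate in $\theta$ and recall that $m_k[F_{<k}]=hF_k$. This gives
\[
m_k[F]=-h(F-F_{<k+1})+O_\prec(\mu\lambda_k),
\]
and \eqref{Tune} follows.

{\bf 2.} Put $\overline M(g):=\E Z_{0,h}(g)$, which also satisfies \eqref{Mb}. Let $g:=P_{ih}\varphi$ with $i\ge1$. Fix $x$ and put $a:=g(x)$. Since $\|\varphi\|_\infty\prec1$, one has $\|\nabla^jg\|_\infty\prec(ih)^{-j/2}$. Hence $\|g-a\|_{x,\bl_k}\prec i^{-1/2}$. For the same reason the part of $g-a$ that is even about $x$ has norm $\prec i^{-1}$. By the reflection invariance of the noise, $D\overline M(a)[\psi](x)=0$ when $\psi$ is odd about $x$. Taylor's formula at order two, \eqref{Mb} and \eqref{Tune} now give
\begin{equation}\label{Tay}
|\overline M(P_{ih}\varphi)(x)|\prec\mu L^{-2}+\mu/i.
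\end{equation}

{\bf 3.} Apply $\E_s$ to \eqref{Blocks}. The first and the last terms are $O_\prec(\mu)$ by \eqref{Mb}. For the other terms, \eqref{Mb} with $j=1$, Lemma \ref{Rough} and \eqref{Max} give
\[
\E_sM_{s_i,s_{i+1}}(w_{s_i})=\E_sM_{s_i,s_{i+1}}(P_{ih}\varphi)+O_\prec(\mu L^2\lambda_k).
\]
Since $s_i\ge s+\eps^2$, the noise after time $s_i$ is independent of the past at time $s$. So the first term on the right is $\overline M(P_{ih}\varphi)$. Summing \eqref{Tay} over $i\le L^2$ yields
\[
|M_{s,t}(\varphi)(x)|\prec\mu\big(1+\log L+L^4\lambda_k\big)\prec\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{RG}]
Assume the statement up to level $k<K$. Let $F$ be $(k+1)$-admissible and $t-s\le h_{k+1}$. Lemma \ref{Mean} is \eqref{Mb} for $j=0$. By \eqref{CO} and \eqref{Ma},
\[
\|Z_{s,t}(\varphi)(x)-M_{s,t}(\varphi)(x)\|_{q,s}^2\prec\Theta^2L^{2d}\int_s^t(t-r)^{-\alpha/2}dr\lesssim\lambda_{k+1}^2.
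\]
One has surely $|\nabla Z_{s,t}(\varphi)|\lesssim\eps^{-3}$. So the supremum over $B(x,\eps)$ is controlled by the maximum over a grid with polynomially many points. As $q$ is arbitrary, \eqref{Zb} follows for $j=0$.

We treat the derivatives by interpolation. For a smooth function $g$ from $[-1,1]$ to a Banach space, and for $n>j$ and $\kappa>0$,
\[
\|g^{(j)}(0)\|\lesssim\eps^{-j\kappa}\sup\|g\|+\eps^{(n-j)\kappa}\sup\|g^{(n)}\|.
\]
Take $\|\psi\|_\infty\le1$. Apply this to $\theta\mapsto M_{s,t}(\varphi+\theta\psi)(x)$, and to $\theta\mapsto Z_{s,t}(\varphi+\theta\psi)$ seen in $L^q\big(\Omega;C_b(B(x,\eps))\big)$. In both cases $\sup\|g^{(n)}\|\prec1$ by Lemma \ref{Rough}. Choose $\kappa$ small and then $n$ large. Since $\mu$ is bounded below by a power of $\eps$, we get \eqref{Zb} and \eqref{Mb} at level $k+1$ with $\|\psi_i\|_\infty$ in place of the weighted norms.

To recover the weights, use a cut-off function to write $\psi_i=\psi_i'+\psi_i''$, where $\psi_i'$ is supported in $B(x,2\bl_{k+1})$ and $\psi_i''$ vanishes on $B(x,\bl_{k+1})$. Then
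\[
\|\psi_i'\|_\infty\le e^2\|\psi_i\|_{x,\bl_{k+1}},\qquad\|\psi_i''\|_{x,\ell_{k+1}}\le e^{1-\Lambda^2}\|\psi_i\|_{x,\bl_{k+1}}.
\]
The term containing only the $\psi_i'$ has just been bounded. Every other term is $O(\eps^\infty)\prod_i\|\psi_i\|_{x,\bl_{k+1}}$ by Lemma \ref{Rough}.
\end{proof}

\section{Identification of the counterterm}\label{Ident}

From now on $C$ denotes constants that do not depend on $\eps$ and, when they appear as exponents, do not depend on $\delta$ either. Let $K$ be the largest integer with $\ell_K^\eta\le L^{-2d-4}$. For small $\delta$ it is positive, and
\begin{equation}\label{Top}
h_K\ge L^{-C}.
\end{equation}
Proposition \ref{RG} applies with $\Theta=1$ and this value of $K$. The functions $C_n$ below are those of $\sigma$ and of the truncated noise $\xi$.

\begin{proposition}\label{Id}
For $\Theta=1$ one has $\big\|F_{<K}-\sum_{n\le N}C_n\big\|_\infty\prec L^C\eps^\eta$.
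\end{proposition}

\begin{proof}
The definition of $F_k$ makes sense for every real coupling $\theta$. Denote the result by $F_k^\theta$. It is smooth in $(\theta,a)$ and $F_k^0=0$.

{\bf 1.} We bound the derivatives in $\theta$ by adding one unknown to the system. On $\R\times\R^{d_0}$ put
\[
\widehat\sigma(y,a):=\big(0,\chi(y)\sigma(a)\big).
\]
Then $\br{\widehat\sigma}\prec1$, with $B+2$ in place of $B$. The new component stays constant if it is constant initially. By induction on $k$, the counterterms of $\widehat\sigma$ at coupling $\Theta$ are therefore $\widehat F_k(y,a)=\big(0,F_k^{\Theta\chi(y)}(a)\big)$.

For $k\le1/\delta$, Proposition \ref{RG} applies up to level $k$ with the coupling $\Theta_k:=L^{-2d-4}\ell_k^{-\eta}$. Differentiating in $y\in[-1,1]$, we get
\begin{equation}\label{Theta}
\sup_{|\theta|\le\Theta_k}\|\partial_\theta^nF_k^\theta\|_\infty\prec\Theta_k^{1-n}\,\eps^\eta/h_k\qquad(n\ge0).
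\end{equation}
Let $G_n$ be the coefficient of $\theta^n$ in the Taylor series of $F^\theta_{<1/\delta}$ at $\theta=0$.

If $k<K$ then $\Theta_k\ge1$. So $F_k^1$ differs from its Taylor polynomial of degree $N$ by
\[
O_\prec\big(\Theta_k^{-N}\eps^\eta/h_k\big)=O_\prec\big(L^{(2d+4)N}\eps^\eta\ell_k^{N\eta-2}\big),
\]
and $N\eta\ge2$. If $k\ge K$, the Taylor coefficients of $F_k^\theta$ of order at most $N$ are $O_\prec(L^C\eps^\eta)$, by \eqref{Theta} and \eqref{Top}. Hence
\begin{equation}\label{FG}
\Big\|F_{<K}^1-\sum_{n\le N}G_n\Big\|_\infty\prec L^C\eps^\eta.
\end{equation}

{\bf 2.} Take now $\Theta=L^{-2d-4}$. For this coupling Proposition \ref{RG} reaches the level $1/\delta$, where $h_{1/\delta}=1$. We prove by induction on $n\ge1$ that
\begin{equation}\label{CG}
\br{\Theta^n(C_n-G_n)}\prec\mu=\Theta\eps^\eta.
\end{equation}
Assume this for all $n'<n$. With $\theta=\Theta\chi(y)$ put
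\[
\widehat F(y,a):=\Big(0,\ F^\theta_{<1/\delta}(a)+\sum_{1\le n'<n}\theta^{n'}(C_{n'}-G_{n'})(a)\Big).
\]
This function is $(1/\delta)$-admissible for $\widehat\sigma$, so $\br{m_{1/\delta}[\widehat F]}\prec\mu$. The Taylor coefficients in $\theta$ of its second component are $C_{n'}$ for $n'<n$, and $G_n$ at order $n$. The Taylor series in $\theta$ of the solution started from a constant solves \eqref{Formal}. By Lemma \ref{Alg}, the coefficient of $y^n$ in $m_{1/\delta}[\widehat F](y,a)$ is thus $\big(0,\Theta^n(C_n-G_n)(a)\big)$. This proves \eqref{CG}, which together with \eqref{FG} gives the statement.
\end{proof}

\section{Convergence to the It\^o solution}\label{Limit}

We prove the two theorems together. Let $u$ solve \eqref{Ito} with $\beta\sigma$ in place of $\sigma$. Set $\gamma:=\eta$ for Theorem \ref{Main} and $\gamma:=\min(\eta,\frac\alpha2,\frac{d-\alpha}2)$ for Theorem \ref{Univ}. We recall from Dalang \cite{Dal} and Sanz-Sol\'e \& Sarr\`a \cite{SS} that $u$ exists, is unique, and satisfies on $[0,T]\times\R^d$, for all $q$ and $\eta'<\eta$,
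\begin{equation}\label{Hol}
\|u_t(x)\|_q\lesssim1,\qquad\|u_t(x)-u_s(y)\|_q\lesssim\big(|t-s|^{1/2}+|x-y|\big)^{\eta'}.
\end{equation}

\subsection{The truncated equation}
By \eqref{Hol} and a diagonal argument there is $B=B_\eps\to\infty$ with $B\prec1$ and
\begin{equation}\label{Tail}
\sup_{t\le T,\,x}\mathbb P\big(|u_t(x)|>B/4\big)=O(\eps^\infty).
\end{equation}
Multiply $f$ and $\sigma$ by $\vartheta(\cdot/B)$, where $\vartheta$ is smooth, supported in the unit ball and equal to $1$ on $B(0,1/2)$. The resulting functions $\widetilde f,\widetilde\sigma$ are Lipschitz uniformly in $\eps$. They satisfy $\|\widetilde f\|_\infty\prec1$ and $\br{\widetilde\sigma}\prec1$. Let $v$ solve \eqref{WZ} with $\widetilde f,\widetilde\sigma$ and the truncated noise $\xi$, but with the original constants $c_\eps(\tau)$. It satisfies $|v|\le B$ and does not depend on $\delta$.

\begin{proposition}\label{Cmp}
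For all $q$ one has $\sup_{t\le T,\,x}\|v_t(x)-u_t(x)\|_q\prec\eps^\gamma$.
\end{proposition}

\begin{proof}
Replacing $W$ by $W(\cdot+\eps^2/2)$ and $\rho$ by $\rho(\cdot-\frac12,\cdot)$ does not change $\xi$. By \eqref{Hol} and the Lipschitz dependence of \eqref{Ito} on its initial condition, it changes $u$ by $O_\prec(\eps^\eta)$ in $L^q$. So we may assume that $\rho$ is supported in $[0,1]\times B(0,1)$.

The Gaussian tails of $V$ give $\|\xi-\xi^\eps\|_q=O(\eps^\infty)$. An induction on $|\tau|$ with H\"older's inequality then shows that the constants of these two noises are $O(\eps^{-C})$ and differ by $O(\eps^\infty)$. Let $\Phi$ be the flow of \eqref{Flow} for $\widetilde\sigma$, with $\Theta=1$ and $F=F_{<K}$. Thus $\mu=\eps^\eta$. By Proposition \ref{Id},
\[
(\partial_t-\Delta)v=\widetilde\sigma(v)\xi-F(v)+g(v),\qquad\|g-\widetilde f\|_\infty\prec L^C\mu.
\]
For small $\delta$ we have $\|g\|_\infty\prec1$. Write $h:=h_K$, and denote by $E(t)$ the supremum of $\|v_r(y)-u_r(y)\|_q$ over $r\le t$ and $y$. It is finite.

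{\bf 1.} {\it A martingale representation.} Fix $(t,x)$. Cut $[0,t]$ into $O(1/h)$ blocks $[b,b']$ of length at most $h$. Cut each block into steps $[r_i,r_{i+1}]$ of length at most $\eps^2$. For a given step put $w_r:=\Phi_{r_i,r}(v_{r_i})$, for $r_i\le r\le b'$. The reaction term of \eqref{Flow} has Lipschitz constant $\prec\mu/\eps^2$. So, surely and in supremum norm,
\[
v_{r_{i+1}}-w_{r_{i+1}}=\int_{r_i}^{r_{i+1}}P_{r_{i+1}-r}\,g(v_r)\,dr+O_\prec\big(\mu(r_{i+1}-r_i)\big).
\]
Put $U_i:=\E_{r_i}\Phi_{r_i,b'}(v_{r_i})$. The last $U_i$ is $v_{b'}$, and the first one is $P_{b'-b}v_b+O_\prec(\mu)$ by \eqref{Mb}. Moreover
\[
U_{i+1}-U_i=(\E_{r_{i+1}}-\E_{r_i})w_{b'}+\E_{r_{i+1}}\big[\Phi_{r_{i+1},b'}(v_{r_{i+1}})-\Phi_{r_{i+1},b'}(w_{r_{i+1}})\big].
\]
By \eqref{Mb} with $j=1$, the last term equals
\[
\int_{r_i}^{r_{i+1}}P_{b'-r}\,g(v_r)\,dr+O_\prec\big(\mu(r_{i+1}-r_i)\big).
\]
Apply $P_{t-b'}$, use the Clark--Ocone formula for the first term, and sum over the steps and the blocks. We get
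\begin{equation}\label{Rep}
v_t(x)=P_tu_0(x)+\int_0^tP_{t-r}\,g(v_r)(x)\,dr+\int_0^t\langle k_r,dW_r\rangle+O_\prec(\mu/h),
\end{equation}
where $k_r(z):=\E_rP_{t-b'}\cD_{r,z}w_{b'}(x)$, with $w$ and $b'$ those of the step containing $r$.

{\bf 2.} {\it The integrand.} Put $r^-:=(r-\eps^2)\vee0$ and, componentwise in $l$,
\[
Y_r(z):=\iint\rho_\eps(r'-r,y-z)\,\E_r\Psi'(V(r',y))\,dr'dy,\qquad k_r^0(z):=p_{t-r}(x-z)\,\sigma(u_{r^-}(z))\,Y_r(z).
\]
We compare $k_r$ with $k_r^0$.

Suppose first that $b'-r\le2\eps^2$. By \eqref{Ma} and \eqref{Hn}, one has $\cN_q(k_r-k_r^0)\prec L^d(t-r)^{-\alpha/4}$. These times form $O(1/h)$ intervals of length at most $2\eps^2$. They contribute $O_\prec(L^{2d}\eps^{2\eta}/h)$ to $\int\cN_q(k_r-k^0_r)^2dr$.

Suppose now that $b'-r>2\eps^2$. By \eqref{Ma2} we may replace $k_r$ by $\E_rP_{t-r-\eps^2}\cD_rw_{r+\eps^2}(x)$. In Duhamel's formula for $\cD_{r,z}w_{r+\eps^2}$, the terms other than the source are $O_\prec(\mu\,e_0(\cdot-z))$, by \eqref{Bump}. Hence, up to an error of $\cN_q$-norm $\prec L^d\mu(t-r)^{-\alpha/4}$, the function $k_r(z)$ equals
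\[
\iint p_{t-r'}(x-y)\,\E_r\big[\widetilde\sigma(w_{r'}(y))\widetilde\Psi'(V(r',y))\big]\,\rho_\eps(r'-r,y-z)\,dr'dy.
\]
On the domain of integration $|y-z|\le\eps$ and $0\le r'-r\le\eps^2\le(t-r)/2$. So
\[
|p_{t-r'}(x-y)-p_{t-r}(x-z)|\lesssim\eps(t-r)^{-1/2}\,p_{4(t-r)}(x-z).
\]
The right hand sides of the equations for $v$ and $w$ are $O_\prec(\mu/\eps^2)$, so $w_{r'}=P_{r'-r^-}v_{r^-}+O_\prec(\mu)$ surely. With \eqref{Hol} this gives $\|w_{r'}(y)-u_{r^-}(z)\|_q\le E(r)+O_\prec(\mu)$. By \eqref{Tail} and the Gaussian tails of $V$, we deduce that
\[
\big\|\widetilde\sigma(w_{r'}(y))\widetilde\Psi'(V(r',y))-\sigma(u_{r^-}(z))\Psi'(V(r',y))\big\|_q\le CE(r)+O_\prec(\mu).
\]
The constant $C$ does not depend on $\eps$, because $\widetilde\Psi'$ and the Lipschitz constant of $\widetilde\sigma$ are uniformly bounded. Altogether
\[
\cN_q(k_r-k_r^0)\le\Big(CE(r)+C\eps(t-r)^{-1/2}+O_\prec(L^d\mu)\Big)(t-r)^{-\alpha/4}.
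\]
Note that $\int_{2\eps^2}^\infty\eps^2s^{-1-\alpha/2}ds\lesssim\eps^{2\eta}$. With \eqref{CO} and \eqref{Top}, the two cases give
\begin{equation}\label{kk}
\Big\|\int_0^t\langle k_r-k_r^0,dW_r\rangle\Big\|_q^2\le C\int_0^t(t-r)^{-\alpha/2}E(r)^2dr+O_\prec(L^C\eps^{2\eta}).
\end{equation}

{\bf 3.} {\it Averaging of $Y$.} Put $o_r(z):=p_{t-r}(x-z)\sigma(u_{r^-}(z))(Y_r(z)-\beta)$. We claim that
\begin{equation}\label{Av}
\Big\|\int_0^t\langle o_r,dW_r\rangle\Big\|_q\prec\eps^\gamma.
\end{equation}
If $\Psi=\mathrm{Id}$ then $Y=\beta=1$ and there is nothing to prove.

In the setting of Theorem \ref{Univ}, one has $Q=J*J$ with $J$ a positive multiple of $|x|^{-(d+\alpha)/2}$. So $\|o_r\|_H=\|J*o_r\|_{L^2}$. By the inequalities of Burkholder and Minkowski, the square of the left hand side of \eqref{Av} is at most a constant times $\int_0^t\int\|J*o_r(y)\|_q^2\,dy\,dr$.

The field $Y_r$ has mean $\beta$ and depends only on the increments of $W$ in $[r-\eps^2,r]$. It is therefore independent of $u_{r^-}$. Since $\Psi''$ is bounded,
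\[
|\cD_{s,z'}Y_r(z)|\lesssim\eps^{-\eta-d}\,\mathbf 1_{|z-z'|\le2\eps}\,\mathbf 1_{r-\eps^2\le s\le r}.
\]
The Gaussian Poincar\'e inequality in $L^q$ then gives, for any deterministic integrable $\phi$,
\[
\Big\|\int\phi(z)(Y_r(z)-\beta)\,dz\Big\|_q^2\lesssim\iint|\phi(z)||\phi(z')|\big(1+|z-z'|/\eps\big)^{-\alpha}dz\,dz'.
\]
Apply this conditionally on $u_{r^-}$, with $\phi(z)=J(y-z)p_{t-r}(x-z)\sigma(u_{r^-}(z))$. Then use \eqref{Hol} and integrate in $y$. For $0<\gamma'<\gamma$ we get
\[
\int\|J*o_r(y)\|_q^2\,dy\lesssim\int p_{2(t-r)}(z)\,|z|^{-\alpha}\big(1+|z|/\eps\big)^{-\alpha}dz\lesssim\eps^{2\gamma'}(t-r)^{-\alpha/2-\gamma'}.
\]
Here we used $2\gamma'<\alpha$ and $\alpha+2\gamma'<d$. The result is integrable in $r$ because $\gamma'<\eta$. This proves \eqref{Av}.

{\bf 4.} {\it Conclusion.} Subtract from \eqref{Rep} the mild form of the equation for $u$. By \eqref{Hol}, replacing $\sigma(u_r)$ by $\sigma(u_{r^-})$ in the stochastic integral costs $O_\prec(\eps^\eta)$. One also has $\|g(v_r)-f(u_r)\|_q\le CE(r)+O_\prec(L^C\mu)$. With \eqref{kk} and \eqref{Av} we obtain
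\[
E(t)^2\le C\int_0^t(t-r)^{-\alpha/2}E(r)^2dr+O_\prec(L^C\eps^{2\gamma}).
\]
Since $\alpha<2$, Gronwall's lemma gives $E(T)\prec L^C\eps^\gamma=\eps^{\gamma-C\delta}$. Now $\delta$ is arbitrarily small, and neither $v$ nor $u$ depends on it.
\end{proof}

\subsection{Removing the truncations}
Almost surely, the reaction term of \eqref{WZ} at $(t,y)$ is Lipschitz in the unknown with constant at most $\Gamma(1+|y|)$, for some finite $\Gamma$ and all $t\le T$. Let $X$ be the Brownian motion with generator $\Delta$ started from $x$, with expectation ${\bf E}_x$. Then
\begin{equation}\label{FK}
{\bf E}_x\exp\Big(\Gamma\int_0^T(1+|X_s|)\,ds\Big)\lesssim\exp\big(C(1+\Gamma^2+\Gamma|x|)\big).
\end{equation}
The Picard iterations for \eqref{WZ} are dominated by the expansion of this exponential. This gives the existence and uniqueness of $u^\eps$ among functions of at most exponential growth.

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Univ}]
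Fix $A\ge1$ and let $\mathcal B:=[0,T]\times B(0,\eps^{-A})$. The function $v$ is surely H\"older continuous, with constant $O(\eps^{-C})$. By \eqref{Hol} and Kolmogorov's criterion, a H\"older norm of $u$ on unit cubes has bounded moments. Take a union bound over a grid with polynomially many points, and use Proposition \ref{Cmp} with $q$ large, together with \eqref{Tail}. Outside an event of probability $O(\eps^\infty)$ we get
\[
\sup_{\mathcal B}|v-u|\le\tfrac12\eps^{\gamma'},\qquad\sup_{\mathcal B}|v|\le B/2.
\]
By Gaussian tail bounds we may also assume that $|V|\le\Lambda$ on $\mathcal B$, and that $|\xi^\eps(t,y)|\le\eps^{-3}(1+|y|)$ on $[0,T]\times\R^d$.

On this event $v$ solves \eqref{WZ} in $\mathcal B$. Outside $\mathcal B$ it solves \eqref{WZ} up to an error at most $\Gamma(1+|y|)$, where $\Gamma=\eps^{-C_1}$ and $C_1\ge1$ does not depend on $A$. The same $\Gamma$ can be used for the Lipschitz constant. Iterating Duhamel's formula for $u^\eps-v$ gives, for $t\le T$ and $|x|\le1/\eps$,
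\[
|u^\eps_t(x)-v_t(x)|\le{\bf E}_x\Big[\mathbf 1_{\{\sup_{s\le T}|X_s|\ge\eps^{-A}\}}\exp\Big(\Gamma\int_0^T(1+|X_s|)\,ds\Big)\Big].
\]
By the Cauchy--Schwarz inequality and \eqref{FK}, this is $O\big(\exp(C\eps^{-2C_1}-\eps^{-2A}/C)\big)$ when $A\geq2$. The choice $A=C_1+1$ makes it $O(\eps^\infty)$, and \eqref{Conv} follows.
\end{proof}

\noindent\textbf{Remarks --} \textbf{1.} {\it The exponent in Theorem \ref{Main} is optimal. Take $d_0=l_0=1$, $f=0$, $\sigma=1$, and let $Q$ be a Riesz kernel, or the Dirac mass if $d=1$. The counterterm vanishes and $u^\eps-u$ is Gaussian. For $t\ge2\eps^2$ its variance is at least $\int_0^{\eps^2}\|p_s-(p*\rho_\eps)(s,\cdot)\|_H^2\,ds$, where the convolution is in spacetime. By scaling this is a constant multiple of $\eps^{2\eta}$. The constant is positive because $\|p_s\|_H$ is unbounded near $s=0$, while the mollified kernel is bounded in $H$.}

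\smallskip

\textbf{2.} {\it For Gaussian noise $c_\eps(\tau)=0$ when $|\tau|$ is odd. For spacetime white noise in dimension one, $N=4$, so only trees with two or four nodes contribute, as in \cite{HP}. If $f$ is bounded and $\sigma\in C_b^\infty$, the moments of $u^\eps$ are $O(\eps^{-C})$. Then \eqref{Conv} also gives convergence in every $L^q(\Omega)$ with rate $\eps^{\gamma'}$, at each spacetime point.}

\smallskip

\textbf{3.} {\it The positivity of $\eta$ is used to make the number of scales finite. The proof therefore says nothing about covariances that satisfy Dalang's condition but not its reinforced form. The symmetry of $\rho$ is used in the second step of Lemma \ref{Mean}. Without it one expects counterterms involving $\nabla u^\eps$.}

\end{document}
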